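\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\dd{\,{\rm d}}
\newcommand\RR{{\mathbb R}}
\newcommand\DD{{\mathbb D}}
\newcommand\ind{{\mathbf 1}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cG{{\mathcal G}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cX{{\mathcal X}}
\newcommand\sfA{{\mathsf A}}
\newcommand\sfE{{\mathsf E}}
\newcommand\sfH{{\mathsf H}}
\newcommand\sfI{{\mathsf I}}
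\newcommand\sfS{{\mathsf S}}
\newcommand\sfa{{\mathsf a}}
\newcommand\sfe{{\mathsf e}}
\newcommand\sfm{{\mathsf m}}

\begin{document}

\title[Failure of entropy maximization]{Failure of entropy maximization in the two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q31, 76B47, 82B26}
\keywords{Euler equations, statistical hydrodynamics, ergodic hypothesis, rearrangements, phase transitions}

\begin{abstract}
Statistical theories of planar perfect fluids predict that a typical flow relaxes to an entropy maximizer among the states compatible with its energy and its vorticity distribution. We prove that in every smooth, bounded, simply connected domain this prediction fails on an $L^2$-open set of bounded vorticities. The solutions and their time averages stay at a positive distance from all Miller--Robert--Sommeria equilibria and from all maximally mixed states. The error can be as large as possible: the theory predicts that a vortex dissolves completely, while the vortex persists forever. We also show that the maximal entropy can fail to be concave in every such domain, and that it fails to be concave for a small vortex patch in the disk once the angular momentum is prescribed.
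\end{abstract}

\maketitle
\tableofcontents

\section{Long-time dynamics and statistical equilibria}

Let $M\subset\RR^2$ be a bounded, simply connected domain with smooth boundary, and let $\cG$ be the inverse of $-\Delta$ with Dirichlet conditions. The vorticity of a perfect fluid in $M$ solves
\begin{equation}\label{eq:Euler}\tag{E}
\partial_t\omega+\boldsymbol u\cdot\nabla\omega=0,\qquad \boldsymbol u=-\nabla^\perp\cG\omega,\qquad \omega|_{t=0}=\omega^{in}.
\end{equation}
For $\omega^{in}\in L^\infty$ there is a unique global solution \cite{Yud}. It is weakly continuous in time, it is a rearrangement of $\omega^{in}$ at each time, and it conserves the energy
\[
\sfE(\omega)=\frac12\int_M\omega\,\cG\omega\dd x=\frac12\int_M|\boldsymbol u|^2\dd x.
\]
We write $\|\omega\|_{\sfE}=\sfE(\omega)^{1/2}$. Since $\cG$ is compact, this norm metrizes the weak topology on bounded subsets of $L^2$. Topological notions refer to the weak topology unless a norm is specified, and $\langle\cdot\rangle$ denotes the average over $M$.

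For $\omega\in L^\infty$, let $\cO(\omega)$ be the closure of the set of functions $\omega\circ\Phi$, with $\Phi$ an area preserving diffeomorphism. It is classical \cite{Ryff65,Ryff67,Sverak,DD} that
\begin{equation}\label{eq:O}
\cO(\omega)=\left\{\omega'\in L^\infty:\ \langle F(\omega')\rangle\le\langle F(\omega)\rangle\ \text{ for all convex }F:\RR\to\RR\right\},
\end{equation}
and that the extreme points of this compact convex set are the rearrangements of $\omega$. The solution and all of its limit points belong to
\[
\cX_{in}=\left\{\omega\in\cO(\omega^{in}):\ \sfE(\omega)=\sfE(\omega^{in})\right\}.
\]
In fact they belong to the connected component of $\cX_{in}$ that contains $\omega^{in}$, which we call $\cC_{in}$.

\subsection{Entropy as a selection principle}
Since Onsager \cite{Onsager}, it has been proposed that the end state of a typical solution can be found by a variational principle on $\cX_{in}$. There are three standard versions.

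\begin{enumerate}[label=(\roman*)]
\item One maximizes over $\cX_{in}$ an entropy $\sfS_f(\omega)=\langle f(\omega)\rangle$, with $f$ continuous and strictly concave. This is the problem studied by Coti Zelati and Delgadino \cite{CZD}.

\item Following Shnirelman \cite{Shn}, one selects the \emph{maximally mixed} states. These are the $\omega\in\cX_{in}$ such that every element of $\cO(\omega)$ with the same energy as $\omega$ is a rearrangement of $\omega$.

\item In the theory of Miller, Robert and Sommeria (MRS) \cite{Miller,RS}, one considers \emph{kernels}, namely functions $k\ge0$ on $M\times M$ with $\langle k(x,\cdot)\rangle=\langle k(\cdot,a)\rangle=1$ for a.e.\ $x$ and $a$. Set
\[
\omega_k(x)=\langle k(x,\cdot)\,\omega^{in}\rangle,\qquad \sfS(k)=-\frac1{|M|^2}\int_{M\times M}k\log k\dd x\dd a\le0.
\]
An \emph{MRS equilibrium} is a function $\omega_k$, where $k$ has finite entropy and maximizes $\sfS$ subject to $\sfE(\omega_k)=\sfE(\omega^{in})$. By Jensen's inequality $\omega_k\in\cX_{in}$, and a maximizing kernel depends on $a$ only through $\omega^{in}(a)$. Hence this agrees with the usual formulation by Young measures.
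\end{enumerate}

We denote by $\cP_{in}\subset\cX_{in}$ the set of all states predicted by (i), for any $f$, by (ii), or by (iii). It is never empty, because the maximum in (i) is attained.

Two questions are basic to these theories. The first is dynamical: do typical solutions approach $\cP_{in}$? The second is thermodynamic: is the maximal entropy a concave function of the energy? The latter was raised by \v Sver\'ak \cite{Sverak}, and it was answered affirmatively in \cite{CZD} for the Boltzmann entropy of a vortex patch in the disk. We show that for general bounded vorticities both questions have a negative answer in every domain.

\subsection{Main results on the dynamics}
Fix $\zeta_0\in L^\infty$ with $\zeta_0\ge0$ and $\sfm:=\langle\zeta_0\rangle>0$. Let $\sfe_{max}$ be the maximum of $\sfE$ on $\cO(\zeta_0)$, and let $\cM$ be the set of maximizers. By strict convexity of $\sfE$, its elements are rearrangements of $\zeta_0$. In the disk, $\cM$ consists of the radially decreasing rearrangement alone (see \cite[Section 3.1]{CZD}). Examples are the centered circular patch and Onsager's vortices at negative temperature.

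\begin{theorem}\label{thm:main}
Let $p\in[1,2)$ and $\eps>0$. There exist $\omega_*\in L^\infty$ and $\delta,c_*>0$ such that the following holds for every $\omega^{in}\in L^\infty$ with $\|\omega^{in}-\omega_*\|_{L^2}<\delta$.
\begin{enumerate}[label=(\alph*)]
\item Every element of $\cC_{in}$ lies within distance $\eps$ of $\cM$ in $L^p$.
\item If $\omega$ belongs to the closed convex hull of $\cC_{in}$ and $\omega'\in\cP_{in}$, then $\|\omega-\omega'\|_{\sfE}\ge c_*$.
\end{enumerate}
In particular, $\cX_{in}$ is disconnected. The solution of \eqref{eq:Euler}, its limit points and its time averages all stay at distance at least $c_*$ from $\cP_{in}$.
\end{theorem}

The set of data in Theorem \ref{thm:main} is open, so it contains smooth functions, and the failure cannot be removed by a genericity assumption. Since the statement concerns $\cC_{in}$, it also applies to any other continuous evolution that mixes vorticity at constant energy. The second result shows that the error of the MRS prediction need not be small.

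\begin{theorem}\label{thm:total}
Let $\zeta_0$ be nonconstant and let $\eps>0$. There exist $\omega_*\in L^\infty$ and $\delta>0$ such that the following holds for every $\omega^{in}\in L^\infty$ with $\|\omega^{in}-\omega_*\|_{L^2}<\delta$.
\begin{enumerate}[label=(\alph*)]
\item For each $\omega\in\cC_{in}$ there is $\bar\zeta\in\cM$ with $\|\omega-\bar\zeta\|_{L^1}+\|\omega-\bar\zeta\|_{\sfE}<\eps$.
\item MRS equilibria exist, and each of them satisfies $\|\omega_k-\sfm\|_{L^1}<\eps$.
\end{enumerate}
\end{theorem}

The $L^1$ distance between $\cM$ and the constant $\sfm$ equals $\|\zeta_0-\sfm\|_{L^1}$, which does not depend on $\eps$. Thus the theory predicts that the vortex is mixed into an almost uniform state, while in reality it survives for all time.

\begin{remark}
The norm $L^1$ in Theorem \ref{thm:total}(a) cannot be replaced by $L^p$ with $p>1$. Suppose that $\omega_n^{in}\to\bar\zeta\in\cM$ in $L^p$, and let $\omega_n\in\cO(\omega^{in}_n)$ have the energy of $\omega^{in}_n$. By \eqref{eq:O} and the compact embedding $L^p\subset H^{-1}$, every weak limit point of $\omega_n$ lies in $\cM$. The convergence is strong in $L^p$ because $\|\omega_n\|_{L^p}\le\|\omega_n^{in}\|_{L^p}$.
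\end{remark}

The function $\omega_*$ is a positive vortex together with a thin layer of negative vorticity, of height at most $b$, along the wall. If a portion of the layer with impulse $I$ detaches, the interaction with the vortex lowers the energy by an amount of order $I$, while self-interaction raises it by at most $Cb^{2/3}I^{4/3}$. Small portions therefore cannot detach. On the other hand, rolling the entire layer into a droplet increases the energy, and the surplus can be spent on mixing. Entropy maximization exploits this possibility, but the fluid cannot reach it.

The closest earlier results are the following. That local energy maximizers are stable is the principle of Kelvin and Arnold, in the form proved by Burton \cite{Bur05}. Multiple local maximizers are known when the domain provides several potential wells, as a dumbbell does \cite{Bur89,Wang}; our barrier needs no such geometry. Dolce and Drivas \cite{DD} proved that $\cX_{in}$ always contains stationary maximally mixed states. They also constructed open sets of data in a channel for which it contains no shear flow compatible with the momentum. We borrow from them the idea that vorticity which is small in $L^1$ can store a large energy. Inviscid damping \cite{BM} yields limits that need not be maximally mixed, but for sets of data that are open only in Gevrey topologies. Wandering sets \cite{Nad,DEJ,EFN} rule out recurrence in strong norms, and \cite{EFN} also rules out attraction by one prescribed equilibrium. These results do not prevent a solution from converging weakly to its own entropy maximizer. For numerical evidence against the statistical predictions, see \cite{DQM}.

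\subsection{On the concavity of the entropy}
Let
\[
\cS(\sfe)=\max\left\{\sfS(k):\ \sfE(\omega_k)=\sfe\right\}
\]
be the maximal MRS entropy. It is shown in \cite{CZD} that concavity follows from uniqueness of the maximizers of the free energy $\sfS-\beta\sfE$. Uniqueness in general settings is left open there, with the suggestion that phase transitions may occur in nontrivial geometries. They occur in all geometries, already for a single patch on a uniform background.

\begin{theorem}\label{thm:convex}
Let $\omega^{in}=1-\eps^{-3}\ind_B$, where $B\subset M$ and $|B|=\eps^4$. For each $\lambda\in(0,1]$, as $\eps\to0$,
\[
\cS\left(\sfE(1)+\frac{\lambda}{8\pi}\eps^2|\log\eps|\right)=-\frac{\eps^4|\log\eps|}{|M|}\left(1+2\sqrt\lambda+o(1)\right).
\]
Consequently, for small $\eps$ the function $\cS$ is not concave, and for some $\beta\in\RR$ the free energy has two maximizers with different energies.
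\end{theorem}

For the mean field theory of point vortices, nonconcavity is known in domains of the second kind \cite{CLMP}, a class that does not contain the disk. First order transitions in special domains were constructed in \cite{BCN}. For quadratic entropies, inequivalence of ensembles is analyzed in \cite{VB}. The mechanism behind Theorem \ref{thm:convex} resembles droplet condensation in a supersaturated gas \cite{BCK}.

\subsection{On the role of angular momentum}
The unit disk $\DD$ carries one more conserved quantity,
\[
\sfA(\omega)=-\frac12\int_\DD(1-|x|^2)\,\omega\dd x.
\]
Let $\cS(\sfe,\sfa)$ be the maximal entropy under the additional constraint $\sfA(\omega_k)=\sfa$. The concavity theorem of \cite{CZD} does not survive this constraint.

\begin{theorem}\label{thm:disk}
Let $M=\DD$ and $\omega^{in}=\ind_B$, where $|B|=\eps^4$. For each $\lambda\in(0,1]$, as $\eps\to0$,
\[
\cS\left(\frac{\lambda}{8\pi}\eps^8|\log\eps|,\,-\eps^5\right)=-\frac{\eps^4|\log\eps|}{\pi}\left(1+2\sqrt\lambda+o(1)\right).
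\]
Consequently, for small $\eps$ the function $\cS(\cdot,-\eps^5)$ is not concave, and for some $\beta\in\RR$ the free energy restricted to $\{\sfA=-\eps^5\}$ has two maximizers with different energies.
\end{theorem}

Up to an additive constant, Theorems \ref{thm:convex} and \ref{thm:disk} also hold for the Boltzmann entropy of the patch density, which is the entropy used in \cite{CZD}. Nonconcavity at fixed angular momentum was observed numerically by Smith and O'Neil \cite{SO} for point vortices, and by Turkington and Liang for patches, as reported in \cite[Section 1.4]{EHT}.

Let us state what is not proved here. If $M$ is not a disk, $\cX_{in}$ accounts for all known conservation laws. If $M$ is a disk, Theorems \ref{thm:main} and \ref{thm:total} concern the variational problems without the constraint on $\sfA$, as in \cite{CZD}. We do not know whether they have an analogue with that constraint. Our dynamical examples change sign. Finally, the conjectures of \v Sver\'ak and Shnirelman on compactness of orbits \cite[Conjecture 4.5]{Elgindi} are not settled by our results.

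\section{An energy barrier near the boundary}

Let $d(x)$ be the distance from $x$ to $\partial M$, and let $M_h=\{d<h\}$. For small $h$, the area $|M_h|$ is comparable to $h$. The letters $c,C$ denote positive constants that depend only on $M$ and $\zeta_0$. The following estimates are proved in Appendix \ref{app}. The last one is a version for bounded domains of the energy--impulse inequalities used for vortex pairs (see, for instance, \cite{AC}).

\begin{lemma}\label{lem:green}
There are constants $0<c_0\le C_0$ and $C_1,C_2>0$ such that
\begin{enumerate}[label=(\alph*)]
\item $c_0\,d\le\cG\zeta\le C_0\,d$ for every $\zeta\in\cO(\zeta_0)$;
\item $\cG\ind_{M_h}\le C_1h\,d$ for every $h>0$;
\item $\sfE(\sigma)\le C_2\,b^{2/3}\left(\int_M d\,\sigma\dd x\right)^{4/3}$ whenever $0\le\sigma\le b$.
\end{enumerate}
\end{lemma}

\subsection{The barrier}
The layer has a circulation $\gamma$ and a maximal height $b$, with
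\begin{equation}\label{eq:param}
0<\gamma\le\gamma_0,\qquad \gamma b\ge K.
\end{equation}
The small constant $\gamma_0<1$ and the large constant $K>1$ depend only on $M$ and $\zeta_0$, and will be fixed in the course of the proofs. Note that $\gamma/b\le\gamma_0^2$. Define $\ell$ and $h$ by
\[
|M_\ell|=\frac\gamma b,\qquad h=\frac{4C_0}{c_0}\,\ell,\qquad\text{so that}\qquad c\,\frac\gamma b\le\ell\le h\le C\,\frac\gamma b.
\]
Since $bh\le C\gamma_0$, we may assume that $C_1bh\le c_0/8$. We introduce
\[
\cK=\left\{\sigma:\ 0\le\sigma\le b,\ \int_M\sigma\dd x=\gamma\right\},\qquad \sfI(\sigma)=\int_{M\setminus M_h}d\,\sigma\dd x,
\]
and
\[
\alpha=\min\left\{\left(\frac{c_0}{8C_2}\right)^3b^{-2},\ \frac{\gamma h}2\right\}.
\]
The set $\cK$ is compact and convex, and $\sfI$ is linear and continuous. Let
\[
\sfe_*=\max\left\{\sfE(\zeta-\sigma):\ \zeta\in\cO(\zeta_0),\ \sigma\in\cK,\ \sfI(\sigma)=0\right\}.
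\]
We choose a maximizing pair $(\zeta_*,\sigma_*)$ and set $\omega_*=\zeta_*-\sigma_*$. We will repeatedly use the identity
\begin{equation}\label{eq:expand}
\sfE(\zeta-\sigma)=\sfE(\zeta)-\int_M\sigma\,\cG\zeta\dd x+\sfE(\sigma).
\end{equation}

\begin{proposition}\label{prop:barrier}
If $\zeta\in\cO(\zeta_0)$, $\sigma\in\cK$ and $\sfI(\sigma)\le\alpha$, then
\[
\sfE(\zeta-\sigma)\le\sfe_*-\frac{c_0}2\,\sfI(\sigma).
\]
\end{proposition}

\begin{proof}
Write $I=\sfI(\sigma)$, $\sigma_1=\sigma\ind_{M_h}$ and $\sigma_2=\sigma-\sigma_1$. Then $\int\sigma_2\le I/h$. We move $\sigma_2$ back to the wall. There is room for it, because
\[
\int_{M_\ell}(b-\sigma_1)\ge\gamma-\int_M\sigma_1=\int_M\sigma_2.
\]
Thus there is $\theta\in[0,1]$ such that $\tau=\theta(b-\sigma_1)\ind_{M_\ell}$ has the same integral as $\sigma_2$. The function $\sigma'=\sigma_1+\tau$ lies in $\cK$ and satisfies $\sfI(\sigma')=0$. The Green function is positive, so $\sfE(\sigma')\ge\sfE(\sigma_1)$, and \eqref{eq:expand} gives
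\[
\sfE(\zeta-\sigma')-\sfE(\zeta-\sigma)\ge\int_M\sigma_2\,\cG\zeta-\int_M\tau\,\cG\zeta-\int_M\sigma_2\,\cG\sigma_1-\sfE(\sigma_2).
\]
By Lemma \ref{lem:green} and the choice of $h$ and $\alpha$,
\begin{align*}
\int_M\sigma_2\,\cG\zeta&\ge c_0I, & \int_M\tau\,\cG\zeta&\le C_0\ell\,\frac Ih=\frac{c_0}4I,\\
\int_M\sigma_2\,\cG\sigma_1&\le C_1bh\,I\le\frac{c_0}8I, & \sfE(\sigma_2)&\le C_2(b^2I)^{1/3}I\le\frac{c_0}8I.
\end{align*}
Therefore $\sfe_*\ge\sfE(\zeta-\sigma')\ge\sfE(\zeta-\sigma)+c_0I/2$.
\end{proof}

We record some further bounds. If $\sigma\in\cK$ and $\sfI(\sigma)\le\alpha$, then $\int_{M\setminus M_h}\sigma\le\alpha/h$ and $\int d\,\sigma\le2\gamma h$. With Lemma \ref{lem:green}(c), this yields
\begin{equation}\label{eq:layer}
\int_{M_h}\sigma\dd x\ge\frac\gamma2,\qquad \sfE(\sigma)\le C\gamma^2\left(\frac\gamma b\right)^{2/3}.
\end{equation}
Testing the definition of $\sfe_*$ with $\zeta\in\cM$ and $\sigma=b\ind_{M_\ell}$, and using \eqref{eq:expand} and \eqref{eq:layer}, we find
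\begin{equation}\label{eq:estar}
\sfe_{max}-C_0\gamma\ell\le\sfe_*\le\sfe_{max}+C.
\end{equation}

\subsection{Splitting of the constraint set}
Let $\delta\in(0,1)$. A \emph{decomposition} of $\omega\in L^2$ is a triple $(\zeta,\sigma,\eta)$ such that
\[
\omega=\zeta-\sigma+\eta,\qquad\zeta\in\cO(\zeta_0),\quad\sigma\in\cK,\quad\|\eta\|_{L^2}\le\delta.
\]
The energy is Lipschitz on bounded subsets of $L^2$. Hence there is $\Lambda=\Lambda(\gamma,b)$ such that every decomposition satisfies
\begin{equation}\label{eq:lip}
|\sfE(\omega)-\sfE(\zeta-\sigma)|\le\Lambda\delta.
\end{equation}
Let $\cT$ be the set of functions that have a decomposition with $\sfI(\sigma)\le\alpha$, and let $\cT'$ be the set of those that have one with $\sfI(\sigma)\ge\alpha$. Both sets are convex and compact.

\emph{From now on $\delta$ is chosen after $\gamma$ and $b$, and is as small as needed in terms of them.} We assume that $\omega^{in}\in L^\infty$ and $\|\omega^{in}-\omega_*\|_{L^2}<\delta$. Then $(\zeta_*,\sigma_*,\omega^{in}-\omega_*)$ is a decomposition of $\omega^{in}$, so that
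\begin{equation}\label{eq:ein}
\omega^{in}\in\cT,\qquad|\sfE(\omega^{in})-\sfe_*|\le\Lambda\delta.
\end{equation}

\begin{proposition}\label{prop:trap}
If $4\Lambda\delta<c_0\alpha$, then $\cC_{in}\subset\cT$.
\end{proposition}

\begin{proof}
The set $\cT\cup\cT'$ is closed, contains $\omega^{in}$, and is invariant under composition with measure preserving maps. Hence it contains $\cO(\omega^{in})$. Suppose that $\omega\in\cX_{in}$ lies in both $\cT$ and $\cT'$. A convex combination of its two decompositions is a decomposition with $\sfI(\sigma)=\alpha$. By \eqref{eq:ein}, \eqref{eq:lip} and Proposition \ref{prop:barrier},
\[
\sfe_*-\Lambda\delta\le\sfE(\omega)\le\sfe_*-\frac{c_0}2\alpha+\Lambda\delta,
\]
which is impossible. So $\cX_{in}$ is the disjoint union of the closed sets $\cX_{in}\cap\cT$ and $\cX_{in}\cap\cT'$, and $\omega^{in}$ belongs to the first.
\end{proof}

\section{Entropy maximizers are out of reach}

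\subsection{The trapped states}
We first locate $\cC_{in}$.

\begin{lemma}\label{lem:close}
For each $\nu>0$ there is $\nu'>0$ with the following property. If $\gamma/b<\nu'$ and $\delta$ is small, then every $\omega\in\cC_{in}$ has a decomposition with $\sfI(\sigma)\le\alpha$ and $\operatorname{dist}_{L^2}(\zeta,\cM)<\nu$.
\end{lemma}

\begin{proof}
Take a decomposition given by Proposition \ref{prop:trap}. By \eqref{eq:expand}--\eqref{eq:ein},
\[
\sfE(\zeta)\ge\sfE(\zeta-\sigma)-\sfE(\sigma)\ge\sfe_{max}-C(\gamma/b)^{2/3}-2\Lambda\delta.
\]
It remains to see that a sequence $\zeta_n\in\cO(\zeta_0)$ with $\sfE(\zeta_n)\to\sfe_{max}$ approaches $\cM$ in $L^2$. Any weak limit point lies in $\cM$, and hence has the same $L^2$ norm as $\zeta_0$. Since $\|\zeta_n\|_{L^2}\le\|\zeta_0\|_{L^2}$, the corresponding subsequence converges strongly.
\end{proof}

The trapped states have more energy than the uniform state. Indeed, $\langle\omega^{in}\rangle=\sfm-\gamma/|M|+O(\delta)$, and $\sfE(\sfm)\le\sfe_{max}$ because $\sfm\in\cO(\zeta_0)$. If $\gamma_0\le\sfm|M|$, it follows that
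\[
\sfE(\langle\omega^{in}\rangle)\le\sfe_{max}-c\gamma+C\delta.
\]
We compare this with \eqref{eq:estar} and \eqref{eq:ein}, recalling that $\ell\le C\gamma_0^2$. For small $\gamma_0$, and then small $\delta$, we obtain
\begin{equation}\label{eq:mean}
\sfE(\langle\omega^{in}\rangle)<\sfE(\omega^{in}).
\end{equation}

Next, we show that no trapped state maximizes the energy among its own rearrangements.

\begin{lemma}\label{lem:droplet}
If $K$ is large and $\delta$ is small, there is a measure preserving bijection $T$ of $M$ such that $\sfE(\omega\circ T)>\sfE(\omega)$ for every $\omega\in\cT$.
\end{lemma}

\begin{proof}
Define $\varrho$ by $\pi\varrho^2=|M_h|$, and let $D$ be a disk of radius $\varrho$ whose center is at distance $2\varrho$ from $\partial M$. We have $\varrho<d<3\varrho$ on $D$. Moreover $h\le C\varrho^2<\varrho$ for small $\gamma_0$, so $D$ and $M_h$ are disjoint. Let $T$ be a measure preserving involution that exchanges $D$ and $M_h$, up to null sets, and fixes all other points.

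Let $(\zeta,\sigma,\eta)$ be a decomposition of $\omega$ with $\sfI(\sigma)\le\alpha$, and write $\zeta^T=\zeta\circ T$ and $\sigma^T=\sigma\circ T$. The function $\zeta^T-\zeta$ is bounded by $C$ and vanishes outside $D\cup M_h$. Lemma \ref{lem:green}(a) gives
\[
|\sfE(\zeta^T)-\sfE(\zeta)|\le\frac12\int_M|\zeta^T-\zeta|\,\cG(\zeta^T+\zeta)\le C\varrho^3,
\qquad
\int_M\sigma^T\cG\zeta^T\le C_0(3\varrho\gamma+\alpha)\le C\gamma\varrho.
\]
By \eqref{eq:G}, the Green function is at least $c$ on $D\times D$. By \eqref{eq:layer}, $\int_D\sigma^T\ge\gamma/2$. Hence $\sfE(\sigma^T)\ge c\gamma^2$. Inserting these bounds and \eqref{eq:layer} into \eqref{eq:expand}, we obtain
\[
\sfE(\zeta^T-\sigma^T)-\sfE(\zeta-\sigma)\ge\gamma^2\left(c-C\frac\varrho\gamma-C\frac{\varrho^3}{\gamma^2}-C\Big(\frac\gamma b\Big)^{2/3}\right).
\]
By \eqref{eq:param}, $\varrho^2\le C\gamma/b\le C\gamma^2/K$. For large $K$ the right-hand side is therefore at least $c\gamma^2/2$. Since $(\zeta^T,\sigma^T,\eta\circ T)$ is a decomposition of $\omega\circ T$, the claim follows from \eqref{eq:lip} when $4\Lambda\delta<c\gamma^2$.
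\end{proof}

\subsection{The predicted states}
The predicted states have the opposite property. This observation is implicit in the theory of maximal mixing \cite{Shn,DD}; we include the short proof.

\begin{lemma}\label{lem:pred}
Assume \eqref{eq:mean}. If $\omega\in\cP_{in}$ and $T$ is a measure preserving bijection of $M$, then $\sfE(\omega\circ T)\le\sfE(\omega)$.
\end{lemma}

\begin{proof}
Since $\langle\omega\rangle=\langle\omega^{in}\rangle$, \eqref{eq:mean} gives $\sfE(\langle\omega\rangle)<\sfE(\omega)$. In particular $\omega$ is not constant. If $\sfE(\omega\circ T)>\sfE(\omega)$, there is $t\in(0,1)$ such that
\[
\omega'=t\,\omega\circ T+(1-t)\langle\omega\rangle\in\cO(\omega)
\]
has the same energy as $\omega$. For every strictly concave $f$, Jensen's inequality yields
\[
\sfS_f(\omega')\ge t\,\sfS_f(\omega)+(1-t)f(\langle\omega\rangle)>\sfS_f(\omega).
\]
Thus $\omega$ does not maximize $\sfS_f$ on $\cX_{in}$. Also, $\omega'$ is not a rearrangement of $\omega$, so $\omega$ is not maximally mixed. Finally, suppose that $\omega=\omega_k$ for a kernel of finite entropy. Then $k\not\equiv1$, so $\sfS(k)<0$. The kernel $k'(x,a)=t\,k(Tx,a)+1-t$ satisfies $\omega_{k'}=\omega'$ and $\sfS(k')\ge t\,\sfS(k)>\sfS(k)$. Hence $\omega$ is not an MRS equilibrium.
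\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Take $b=K/\gamma$. Every $\sigma\in\cK$ satisfies
\[
\|\sigma\|_{L^p}\le b^{1-1/p}\gamma^{1/p}=K^{1-1/p}\gamma^{2/p-1},
\]
which tends to $0$ with $\gamma$ because $p<2$. Part (a) follows from Lemma \ref{lem:close}, by choosing first $\gamma$ and then $\delta$ small.

For part (b), let $T$ be the map of Lemma \ref{lem:droplet}, and consider the compact set
\[
\mathcal B=\left\{\omega:\ \|\omega\|_{L^2}\le\|\omega_*\|_{L^2}+1,\ \ \sfE(\omega\circ T)\le\sfE(\omega)\right\}.
\]
It is disjoint from the compact set $\cT$. Hence the distance $c_*$ between them in the norm $\|\cdot\|_{\sfE}$ is positive, and it does not depend on $\omega^{in}$. By Lemma \ref{lem:pred}, $\cP_{in}\subset\mathcal B$. By Proposition \ref{prop:trap} and the convexity of $\cT$, the closed convex hull of $\cC_{in}$ lies in $\cT$. \qed

\subsection{Proof of Theorem \ref{thm:total}}
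We now fix $\gamma<\min\{\gamma_0,\eps/4\}$ and let $b$ be large. Every $\sigma\in\cK$ has $\|\sigma\|_{L^1}=\gamma$, so part (a) follows from Lemma \ref{lem:close} and \eqref{eq:layer}. We prove part (b) in two steps. For a kernel $k$ and a function $v$ we write $v_k(x)=\langle k(x,\cdot)v\rangle$. Then
\[
\omega_k=(\zeta_*)_k-(\sigma_*)_k+\eta_k,\qquad \eta=\omega^{in}-\omega_*,
\]
and $v\mapsto v_k$ does not increase any $L^p$ norm.

\medskip
\noindent\textit{Step 1. An admissible kernel with almost zero entropy.}
Let $D$ be the disk with $|D|=|M_h|$ centered at a fixed point of $M$. Set $q=|M_h|/|M|$ and
\[
k_1=\frac1q\,\ind_{D\times M_h}+\frac1{1-q}\,\ind_{(M\setminus D)\times(M\setminus M_h)}.
\]
This is a kernel. As $b\to\infty$ we have $q\to0$, and hence
\[
\sfS(k_1)=q\log q+(1-q)\log(1-q)\to0.
\]
Since $\sigma_*$ vanishes outside $M_h$, we have $(\sigma_*)_{k_1}=\gamma\ind_D/|D|$. By \eqref{eq:G}, the Green function is at least $c\log(1/|D|)$ on $D\times D$ for large $b$. Therefore
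\[
\|\omega_{k_1}\|_{\sfE}\ge c\gamma\sqrt{\log(1/|D|)}-C\to\infty.
\]
On the other hand, if $\Lambda\delta\le1$, then $\sfE(\omega^{in})\le C$ by \eqref{eq:estar} and \eqref{eq:ein}. In view of \eqref{eq:mean}, for large $b$ there is $t\in(0,1)$ such that the kernel $k_t=tk_1+1-t$ satisfies $\sfE(\omega_{k_t})=\sfE(\omega^{in})$. By concavity, $\sfS(k_t)\ge\sfS(k_1)$.

\medskip
\noindent\textit{Step 2. Conclusion.}
The kernels with $\sfE(\omega_k)=\sfE(\omega^{in})$ and $\sfS(k)\ge\sfS(k_1)$ form a nonempty set. It is weakly compact in $L^1(M\times M)$ by the Dunford--Pettis theorem, and $\sfS$ is weakly upper semicontinuous on it. So a maximizer $k$ exists, and every maximizer satisfies $|\sfS(k)|\le|\sfS(k_1)|$. By Pinsker's inequality,
\[
\|(\zeta_*)_k-\sfm\|_{L^1}\le\frac{\|\zeta_0\|_{L^\infty}}{|M|}\int_{M\times M}|k-1|\le|M|\,\|\zeta_0\|_{L^\infty}\sqrt{2|\sfS(k_1)|}.
\]
Hence $\|\omega_k-\sfm\|_{L^1}\le C\sqrt{|\sfS(k_1)|}+\gamma+C\delta$. This is less than $\eps$ for large $b$ and small $\delta$. \qed

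\section{Nonconcavity of the maximal entropy}

In this section constants depend only on $M$ unless indicated. We write $L=|\log\eps|$ and $\sfH(\rho)=\int_M\rho\log\rho\dd x$.

\subsection{Reduction to probability densities}
In Theorems \ref{thm:convex} and \ref{thm:disk}, $\omega_k$ is determined by $(\ind_B)_k=\eps^4\rho$. Here $\rho$ ranges over the probability densities on $M$ with $\rho\le\eps^{-4}$. Let $g(z)=-z\log z-(1-z)\log(1-z)$. By Jensen's inequality, the largest entropy of a kernel that produces a given $\rho$ is attained when $k(x,\cdot)$ is constant on $B$ and on $M\setminus B$. It equals
\begin{equation}\label{eq:FD}
\langle g(\eps^4\rho)\rangle-g\left(\frac{\eps^4}{|M|}\right)=-\frac{\eps^4}{|M|}\big(\sfH(\rho)+O(1)\big),
\end{equation}
where we used that $0\le-(1-z)\log(1-z)\le z$. The Boltzmann entropy of $\eps^4\rho$ is $-\eps^4\sfH(\rho)/|M|$ plus a constant, so the same analysis applies to it.

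In Theorem \ref{thm:convex} we have $\omega_k=1-\eps\rho$, and the energy constraint reads
\begin{equation}\label{eq:c3}
\sfE(\rho)-\frac1\eps\int_M\rho\,\cG1\dd x=\frac{\lambda L}{8\pi}.
\end{equation}
In Theorem \ref{thm:disk} we have $\omega_k=\eps^4\rho$, and the constraints read
\begin{equation}\label{eq:c4}
\sfE(\rho)=\frac{\lambda L}{8\pi},\qquad\int_\DD\phi\,\rho\dd x=\eps,\qquad\text{where }\phi(x)=\frac{1-|x|^2}2.
\end{equation}
Both $\cG1$ and $\phi$ are comparable to $d$. Let $\cA_\lambda$ be the set of probability densities $\rho\le\eps^{-4}$ that satisfy \eqref{eq:c3} in the first case and \eqref{eq:c4} in the second. The asymptotic formulas in both theorems follow from \eqref{eq:FD} and the next statement.

\begin{proposition}\label{prop:H}
Fix $\lambda\in(0,1]$. For small $\eps$ the set $\cA_\lambda$ is nonempty, and
\[
\inf_{\cA_\lambda}\sfH=\big(1+2\sqrt\lambda+o(1)\big)L.
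\]
\end{proposition}

\subsection{An entropy inequality near the boundary}
The lower bound comes from splitting a density into a dilute part and a condensed part. We estimate the potential by Young's inequality, as in \cite{BrM}.

\begin{lemma}\label{lem:HLS}
Let $\rho$ be a bounded probability density with $\int_M d\,\rho\dd x\le r$. Set
\[
\mu=\int_{\{\rho>r^{-2}\}}\rho\dd x,\qquad N=\int_M\rho\log_+(r^2\rho)\dd x.
\]
Then, for each $q\in(0,2)$,
\[
\sfE(\rho)\le\frac{\mu N}{4\pi q}+C_q,\qquad\sfH(\rho)\ge(1+\mu)\log\frac1r+N-C.
\]
\end{lemma}

\begin{proof}
Let $\rho_2=\rho\ind_{\{\rho>r^{-2}\}}$ and $\rho_1=\rho-\rho_2$. By \eqref{eq:Glog},
\[
G(x,y)\le\frac1{2\pi}\log_+\frac r{|x-y|}+\frac{d(x)}r+C.
\]
On the ball $B_r(x)$ we apply the inequality $uv\le u\log_+u+e^v$ with $u=r^2\rho_i(y)$ and $v=q\log(r/|x-y|)$. This gives
\[
q\int_M\rho_i(y)\log_+\frac r{|x-y|}\dd y\le\int_M\rho_i\log_+(r^2\rho_i)\dd y+\frac{2\pi}{2-q}.
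\]
The integral on the right is $0$ for $i=1$ and $N$ for $i=2$. Hence
\[
\cG\rho_1\le\frac dr+C_q,\qquad\cG\rho_2\le\frac N{2\pi q}+\frac dr+C_q.
\]
The energy bound follows from $2\sfE(\rho)=\int(\rho_1+2\rho_2)\cG\rho_1+\int\rho_2\,\cG\rho_2$ and $\int d\,\rho\le r$.

For the entropy, we have $\sfH(\rho)=\sfH(\rho_1)+\sfH(\rho_2)$ and $\sfH(\rho_2)=N+2\mu\log(1/r)$. Let $w=r^{-1}e^{-d/r}$. Since $|M_h|\le Ch$ for all $h$, we have $\int w\le C$. The inequality $u\log u\ge u\log w-w$ then gives
\[
\sfH(\rho_1)\ge(1-\mu)\log\frac1r-\frac1r\int_M d\,\rho_1-\int_Mw\ge(1-\mu)\log\frac1r-C.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:H}}
We prove the two bounds separately.

\medskip
\noindent\textit{Step 1. Lower bound.}
Let $\rho\in\cA_\lambda$. Since $\rho\le\eps^{-4}$, Lemma \ref{lem:HLS} with $r=\operatorname{diam}M$ gives $\sfE(\rho)\le CL$. Either \eqref{eq:c3} or \eqref{eq:c4} then implies
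\[
\int_M d\,\rho\dd x\le C\eps L,\qquad\sfE(\rho)\ge\frac{\lambda L}{8\pi}.
\]
We apply the lemma again with $r=C\eps L$, for which $\log(1/r)=(1-o(1))L$. Its first inequality gives $\mu N\ge q\lambda L/2-C_q$. Its second inequality and the arithmetic-geometric mean inequality give
\[
\sfH(\rho)\ge\log\frac1r+2\sqrt{\mu N\log\frac1r}-C\ge\left(1+2\sqrt{\frac{q\lambda}2}-o(1)\right)L,
\]
uniformly on $\cA_\lambda$. It remains to let $q\to2$.

\medskip
\noindent\textit{Step 2. Upper bound.}
Set $\mu=\sqrt\lambda$. For $0<\varrho\le\eps/2$, consider a droplet together with a layer,
\[
\rho^\varrho=\mu\,\frac{\ind_{D_\varrho}}{|D_\varrho|}+(1-\mu)\,\frac{\ind_{M_h}}{|M_h|},
\]
where $D_\varrho$ is a disk of radius $\varrho$. In the case \eqref{eq:c3}, we take $h=\eps$ and center $D_\varrho$ at a fixed point with $d=\eps$. In the case \eqref{eq:c4}, we take $M_h=\{\phi<2\eps\}$ and center $D_\varrho$ at the point of the positive horizontal axis where $\phi=\eps+\varrho^2/4$. Then $\phi$ has average $\eps$ on both $M_h$ and $D_\varrho$, so the second condition in \eqref{eq:c4} holds for every $\varrho$.

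In both cases $h$ is comparable to $\eps$, and $\eps/2\le d\le4\eps$ on $D_\varrho$. In particular $\int d\,\rho^\varrho\le C\eps$. By \eqref{eq:G},
\[
G(x,y)=\frac1{2\pi}\log\frac\eps{|x-y|}+O(1)\qquad\text{on }D_\varrho\times D_\varrho.
\]
By Lemma \ref{lem:green}(b), the terms of $\sfE(\rho^\varrho)$ that involve the layer are $O(\eps)$. Therefore the left-hand side of \eqref{eq:c3}, or of the first condition in \eqref{eq:c4}, equals
\[
\frac\lambda{4\pi}\log\frac\eps\varrho+O(1).
\]
It depends continuously on $\varrho$. Hence it takes the value $\lambda L/(8\pi)$ at some $\varrho$ with $C_\lambda^{-1}\eps^{3/2}\le\varrho\le C_\lambda\eps^{3/2}$. For this radius $\rho^\varrho\le C_\lambda\eps^{-3}\le\eps^{-4}$, so $\rho^\varrho\in\cA_\lambda$. By convexity of $\sfH$,
\[
\sfH(\rho^\varrho)\le3\mu L+(1-\mu)L+C_\lambda=(1+2\sqrt\lambda)L+C_\lambda.
\]
This concludes the proof. \qed

\subsection{Proof of Theorems \ref{thm:convex} and \ref{thm:disk}}
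Only the final assertions remain. Write $\cS$ for the maximal entropy as a function of the energy, with $\sfa=-\eps^5$ fixed in the second case. The function $\lambda\mapsto-1-2\sqrt\lambda$ is strictly convex. Applying the asymptotic formula at $\lambda=1/3$, $2/3$ and $1$ shows that $\cS$ is not concave for small $\eps$.

The admissible densities form a compact convex set, on which the energy is continuous and the left-hand side of \eqref{eq:FD} is bounded and upper semicontinuous. Hence $\cS$ is bounded and upper semicontinuous on a compact interval. Let $\sfe$ be an interior point at which $\cS$ lies strictly below its concave envelope, and let $\beta$ be the slope of a supporting line of the envelope at $\sfe$. By compactness, the value of the envelope at $\sfe$ is attained on a chord of the graph of $\cS$, with endpoints at energies $\sfe_1<\sfe<\sfe_2$. Both endpoints lie on the supporting line. The entropy maximizers at $\sfe_1$ and $\sfe_2$ therefore both maximize $\sfS-\beta\sfE$. \qed

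\appendix
\section{Estimates for the Green function}\label{app}

Let $\varphi:M\to\DD$ be a Riemann map. Since $\partial M$ is smooth, $\varphi$ extends to a diffeomorphism of the closures \cite[Chapter 3]{Pom}. In particular it is bi-Lipschitz, and $1-|\varphi|^2$ is comparable to $d$. The kernel of $\cG$ is
\[
G(x,y)=\frac1{4\pi}\log\left(1+\frac{(1-|\varphi(x)|^2)(1-|\varphi(y)|^2)}{|\varphi(x)-\varphi(y)|^2}\right).
\]
Hence, for some $C\ge1$,
\begin{equation}\label{eq:G}
\frac1{4\pi}\log\left(1+\frac{d(x)d(y)}{C|x-y|^2}\right)\le G(x,y)\le\frac1{4\pi}\log\left(1+\frac{Cd(x)d(y)}{|x-y|^2}\right).
\end{equation}
Put $t=d(x)/|x-y|$. Since $d(y)\le d(x)+|x-y|$, the argument of the last logarithm is at most $1+Ct(t+1)\le(1+Ct)^2$. We deduce that
\begin{equation}\label{eq:Glog}
G(x,y)\le\frac1{2\pi}\log_+\frac{d(x)}{|x-y|}+C
\end{equation}
and
\begin{equation}\label{eq:Gmin}
c\,d(x)d(y)\le G(x,y)\le C\,d(x)\min\left\{\frac1{|x-y|},\ \frac{d(y)}{|x-y|^2}\right\}.
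\end{equation}
Comparison with the disk through $\varphi$ also gives $|M_h\cap B_r(x)|\le Chr$ for all $h,r>0$ and $x\in M$.

\begin{proof}[Proof of Lemma \ref{lem:green}]
(a) If $\zeta\in\cO(\zeta_0)$, then $0\le\zeta\le\|\zeta_0\|_{L^\infty}$ and $\langle\zeta\rangle=\sfm$. Thus at least half of the mass of $\zeta$ lies at distance at least $c$ from the boundary, and $\int d\,\zeta\ge c$. Both bounds now follow from \eqref{eq:Gmin}.

(b) We use the first bound in the minimum in \eqref{eq:Gmin} on $B_h(x)$, and the second on the annuli $2^jh\le|x-y|<2^{j+1}h$. This gives
\[
\cG\ind_{M_h}(x)\le Cd(x)\left(2\pi h+\sum_{j\ge0}\frac h{(2^jh)^2}\,\big|M_h\cap B_{2^{j+1}h}(x)\big|\right)\le Ch\,d(x).
\]

(c) Let $J=\int d\,\sigma$, which we may assume to be positive. Splitting at $|x-y|=r$ and using \eqref{eq:Gmin}, we get
\[
\cG\sigma(x)\le Cd(x)\left(br+\frac J{r^2}\right).
\]
The choice $r=(J/b)^{1/3}$ yields $\cG\sigma\le Cb^{2/3}J^{1/3}d$. Integrating against $\sigma$ proves the claim.
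\end{proof}

\end{document}
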